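\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\bK{\mathbf K}
\newcommand\ctop{\chi_{\mathrm{top}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Stab}{Stab}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Calabi--Yau threefold with fundamental group of order 23}
\author{Claude}
\date{Autonomous unpublished manuscript}

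\begin{abstract}
We prove that the cyclic group of order $23$ acts freely on a simply connected projective Calabi--Yau threefold.
The threefold is obtained from a fixed component of an automorphism of a $48$-dimensional symplectic variety.
We construct it in large positive characteristic, using an autoequivalence of order $23$ of a supersingular K3 surface, and then lift it to characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Calabi--Yau threefold} we mean a smooth complex projective threefold with trivial canonical bundle and finite fundamental group.
The classical example that is not simply connected is the quotient of the Fermat quintic by a free action of $\Z/5$.
The Fermat hypersurface of degree $p$ gives a similar example for each larger prime $p$, but its dimension is $p-2$.

It is an open problem which groups, and even which groups of prime order, occur in dimension three.
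To our knowledge, the orders of the groups in the literature involve only the primes $2$, $3$, $5$ and $7$.
We settle the case of the prime $23$.

\begin{thm}\label{thm:main}
There is a Calabi--Yau threefold $X$ with $\ctop(X)=2$ that has a connected cyclic \'etale cover of degree $23$.
Consequently, there is a Calabi--Yau threefold with fundamental group $\Z/23$.
\end{thm}

\begin{rem}
(1) The second assertion follows from the first by taking the cover of $X$ attached to a subgroup of order $23$ of $\pi_1(X)$.
We do not determine whether this subgroup is all of $\pi_1(X)$.
Of the Hodge numbers we prove only that $h^{1,1}(X)=h^{2,1}(X)+1$.

(2) The number $23$ comes from the rank $24$ of the Mukai lattice of a K3 surface: it is the largest prime order of an isometry of such a lattice.
No complex K3 surface has an automorphism of this order.
\end{rem}

Earlier examples come mostly from explicit equations.
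Beauville \cite{Be2} realized the quaternion group.
The threefolds of Gross--Popescu \cite{GP}, which are fibered in abelian surfaces, carry free actions of groups such as $(\Z/7)^2$ and $(\Z/8)^2$.
Borisov--Hua \cite{BH} found nonabelian groups of order $64$.
Braun \cite{Bra} classified the free linear actions on complete intersections in products of projective spaces.
Batyrev--Kreuzer \cite{BK} showed that toric hypersurfaces give only the orders $2$, $3$ and $5$.
See \cite{Da} for a survey.

Our construction belongs to a different line of work.
Sacc\`a \cite{Sa} obtained Calabi--Yau manifolds with fundamental group $\Z/2$ as moduli spaces of sheaves on Enriques surfaces.
Beckmann--Oberdieck \cite{BO} and Perry--Pertusi--Zhao \cite{PPZ} described fixed loci in moduli spaces of stable objects by means of equivariant categories.
Boissi\`ere--Camere--Mongardi--Sarti \cite{BCMS} used ideal lattices to find a hyperk\"ahler fourfold with an automorphism of order $23$.

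\medskip

The proof runs as follows.
In Section \ref{sec:auto} we construct a supersingular K3 surface with an autoequivalence of order $23$ that fixes a stability condition.
It acts on moduli spaces of stable objects of dimensions $4$, $14$ and $48$, and these actions lift to characteristic zero.
An invariant stable object has $23$ linearizations, so each fixed locus has an \'etale cover of degree $23$.
In Section \ref{sec:formulas} we prove two formulas that control the Chern classes and the cohomology of this cover.

The main difficulty is to show that the component we want is not empty.
In Section \ref{sec:points} we determine the fixed points in dimension $4$ and use them to find two particular fixed points in dimension $14$.
Extensions between the corresponding objects give a line in the $48$-dimensional space.
In Section \ref{sec:proof} we show that the fixed component containing this line lifts to the required threefold.

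\section{An autoequivalence of order 23}\label{sec:auto}

\subsection{The lattice}

Let $N$ be the positive definite lattice with basis $h,y$, where $h^2=2$, $y^2=12$ and $h\cdot y=-1$.
Put $y'=y+h$ and $u=y+y'$. Then
\[
y'^2=12,\quad y\cdot y'=11,\quad u^2=46,\quad u\cdot h=0,\quad u\cdot y=23 .
\]

Let $\zeta$ be a primitive $23$rd root of unity.
By Dirichlet's theorem for ray classes, there is a totally positive $\lambda\in\Z[\zeta+\zeta^{-1}]$ with $\lambda\equiv-1 \pmod{1-\zeta}$ whose norm from $\Q(\zeta+\zeta^{-1})$ is a prime $\ell>10^{20}$.
We have $\ell\equiv(-1)^{11}=-1\pmod{23}$, so $\Z[\zeta]/\lambda=\F_{\ell^2}$.
Give $N_\Q\oplus\Q(\zeta)$ the form
\[
(x,t)^2=x^2-\tfrac1{23}\Tr_{\Q(\zeta)/\Q}(\lambda t\bar t),
\]
and put
\[
\Lambda=\bigl(N\oplus(1-\zeta)\Z[\zeta]\bigr)+\Z x_0,\qquad x_0=(u/23,\,5).
\]
The trace of $\lambda$ is even and congruent to $1$ modulo $23$, so $x_0^2\in 2\Z$.
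It follows that $\Lambda$ is an even lattice of signature $(2,22)$ and discriminant $23\cdot23\ell^2/23^2=\ell^2$.

The isometry $g(x,t)=(x,\zeta t)$ preserves $\Lambda$, and its invariant lattice is $N$.
It acts on $\Lambda^\vee/\Lambda\cong\F_{\ell^2}$ as multiplication by $\zeta$.
Hence the discriminant form is anisotropic, and $g$ preserves each of its two isotropic lines over $k=\overline\F_\ell$.

\begin{lem}\label{lem:gap}
If $v=(x,t)\in\Lambda$ satisfies $v^2\ge-2$ and $x^2\le48$, then $v\in N$.
\end{lem}

\begin{proof}
We have $t\in\Z[\zeta]$.
If $t\ne0$, the inequality of arithmetic and geometric means gives $\frac1{23}\Tr(\lambda t\bar t)\ge\frac{22}{23}\ell^{1/11}>50$.
\end{proof}

Let $Y$ be the supersingular K3 surface of Artin invariant $1$ over $k$.
An even indefinite $\ell$-elementary lattice of this rank is determined by its signature and discriminant.
We may therefore identify $\Lambda$ with the Mukai lattice $\Z\oplus\NS(Y)\oplus\Z$.
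We do so in such a way that $(h,u)$ is a positively oriented basis of a positive plane.
Cohomology of varieties over $k$ means \'etale cohomology with coefficients in $\overline\Q_{23}$ unless stated otherwise.

\subsection{Moduli spaces of stable objects}

We use the following known results.

\smallskip\noindent
(S1) \cite{Bri}
The distinguished component $\Stab^\dagger(Y)$ of the space of stability conditions covers the space of central charges that span a positively oriented positive plane orthogonal to no $(-2)$-vector.
The walls for a given Mukai vector are locally finite.
A stability condition in $\Stab^\dagger(Y)$ for which all skyscraper sheaves are stable of one phase is determined by this phase and its central charge.
Up to $\mathrm{GL}_2^+(\mathbb R)$, that charge is $\exp(B+i\omega)$ with $\omega$ ample.

\smallskip\noindent
(S2) \cite{MYY2}, \cite[Section 7]{BM}
Let $v$ be primitive and let $\sigma\in\Stab^\dagger(Y)$ be generic for $v$.
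If $v^2=0$, the moduli space $M_\sigma(v)$ is a K3 surface and its universal family gives a derived equivalence with $Y$.
If $v^2>0$, a derived equivalence identifies $M_\sigma(v)$ with a nonempty smooth projective moduli space of slope-stable bundles on a K3 surface.

\smallskip\noindent
(S3) \cite[Section 2]{Ch}, \cite[Section 5.1]{Ya}
If moreover $0<v^2=2n-2\le46$, then $M=M_\sigma(v)$ is symplectic and has a lift to the Witt ring of $k$ whose generic fiber is of $\mathrm{K3}^{[n]}$-type.
It has the Hodge numbers of that fiber and torsion-free crystalline cohomology, and its Hodge--de Rham spectral sequence degenerates.
The Mukai map identifies $v^\perp\otimes\overline\Q_{23}$ with $H^2(M)$.

\begin{rem}
The papers \cite{Bri} and \cite{BM} are written over $\C$.
The proofs of (S1) and (S2) use about the surface only Serre duality, Riemann--Roch, the Hodge index theorem, and the moduli spaces of stable sheaves with their Fourier--Mukai transforms.
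In characteristic $\ell$ the latter are provided by \cite{La,LO,FL}; see also \cite{MYY1}, which works over any field.

In general (S2) involves Brauer classes.
None occurs here: the discriminant form is anisotropic, so every primitive isotropic vector of $\Lambda$ has divisibility $1$.

For the unramified lift in (S3), note that $v^2$ is prime to $\ell$.
After twisting by a line bundle and perturbing the polarization $H$, the classes $H$ and $c_1$ span a lattice of discriminant prime to $\ell$.
They therefore lift to the Witt ring together with the surface.
The cohomological assertions then follow, as in the cited papers, from the theorems of Deligne--Illusie and Fontaine--Messing and from \cite{Ma2}.
\end{rem}

\subsection{Statement of the results}

By Lemma \ref{lem:gap}, $N^\perp$ contains no $(-2)$-vector.
So there is $\sigma\in\Stab^\dagger(Y)$ with central charge
\[
Z(v)=v\cdot h/\sqrt2+i\,v\cdot u/\sqrt{46}.
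\]
From now on, stable means $\sigma$-stable.
We fix the phases
\[
0=\phi(h)<\phi(y')<\phi(u)<\phi(y)<1 .
\]
A stable object has $v^2\ge-2$, and the vectors $h,y,y',u$ are primitive in $N$.
By Lemma \ref{lem:gap}, every semistable object with one of these vectors is stable.
We obtain fine moduli spaces $M(h)$, $M(y)$, $M(y')$, $M(u)$ of dimensions $4$, $14$, $14$, $48$.

\begin{prop}\label{prop:auto}
There is an autoequivalence $\Phi$ of $D^b(Y)$ that acts on $\Lambda$ as $g$, fixes $\sigma$, and satisfies $\Phi^{23}\cong\mathrm{id}$.
\end{prop}

Thus $G=\langle\Phi\rangle\cong\Z/23$ acts on the four moduli spaces.

\begin{prop}\label{prop:lift}
Let $M$ be one of these spaces.
Then $G$ acts nontrivially on $H^0(M,\Omega^2)$, and $M$ lifts with its $G$-action to a smooth projective scheme over the Witt ring of $k$.
\end{prop}

We also need a way to produce stable objects.
Arguments of the following kind appear, for example, in \cite{LLPZ}.

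\begin{lem}\label{lem:ext}
Let $A,B$ be stable, with Mukai vectors in $\{\pm h,y,y'\}$ that form a basis of $N$.
Assume $\phi(A)<\phi(B)<\phi(A)+1$.
Then the middle term of every nonsplit triangle $A\to E\to B$ is stable.
\end{lem}

\begin{proof}
Suppose not, and let $F$ be a stable subobject of the first Harder--Narasimhan factor of $E$.
Both $F$ and the cone of $F\to E$ have phases in $[\phi(A),\phi(B)]$.
Hence $Z(F)$ lies in the parallelogram spanned by $Z(A)$ and $Z(B)$.
By Lemma \ref{lem:gap} we have $v(F)\in N$, so $Z(F)$ is a vertex.
Since $F\neq E$ and its phase is at least that of $Z(E)$, we get $v(F)=v(B)$.
Now $\Hom(F,A)=0$, so $F\to B$ is nonzero.
It is then an isomorphism, and the triangle splits.
\end{proof}

\subsection{Proof of Proposition \ref{prop:auto}}

Huybrechts \cite{Hu} lifted isometries to autoequivalences fixing a stability condition over $\C$.
We use the same idea with the crystalline Torelli theorem.

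Let $w_1=(0,0,1)$ and $w_2=gw_1$.
For $\sigma_1$ in a small connected neighborhood of $\sigma$, let $\sigma_2$ be the stability condition near $\sigma$ with central charge $Z_{\sigma_1}\circ g^{-1}$.
Choose $\sigma_1$ so that $\sigma_i$ is generic for $w_i$ for $i=1,2$.
By (S2) we have K3 surfaces $Y_i=M_{\sigma_i}(w_i)$ and equivalences $\Psi_i\colon D^b(Y_i)\to D^b(Y)$.

The isometry $\Psi_2^{-1}g\Psi_1$ of Mukai lattices preserves $(0,0,1)$.
After twisting $\Psi_2$ by a line bundle, it is induced by an isometry $\NS(Y_1)\to\NS(Y_2)$.
It matches the central charges, so by (S1) it sends an ample class to an ample class.

It also extends to crystalline cohomology.
Indeed, the $\Psi_i$ do \cite{LO}.
So does $g$, because the crystalline cohomology of $Y$ is the overlattice of $\Lambda$ over the Witt ring given by an isotropic line in $(\Lambda^\vee/\Lambda)\otimes k$.
By Ogus's theorem \cite{Og}, an isometry with these two properties is induced by a unique isomorphism $f\colon Y_1\to Y_2$.

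Put $\Phi=\Psi_2f_*\Psi_1^{-1}$.
By (S1), after an even shift we have $\Phi\sigma_1=\sigma_2$.
By uniqueness of lifts to a covering space, this equality holds on the whole neighborhood.
In particular $\Phi\sigma=\sigma$.

The functor $\Phi^{23}$ acts trivially on $\Lambda$ and fixes $\sigma$, so it fixes $\sigma_1$.
Hence $\Psi_1^{-1}\Phi^{23}\Psi_1$ permutes the skyscraper sheaves, and is an automorphism of $Y_1$ composed with a line bundle twist.
It acts trivially on the Mukai lattice, so it is the identity by the uniqueness in Ogus's theorem.
\qed

\subsection{Proof of Proposition \ref{prop:lift}}

Let $M=M(v)$, of dimension $2n$.
By (S3), $H^2(M)^G$ is spanned by the class of the determinant line bundle attached to a generator $x$ of $v^\perp\cap N$.
The \'etale and crystalline characters of $G$ agree \cite{KM}, so $H^2_{\mathrm{dR}}(M)^G$ is also one-dimensional.

The top self-intersection of this line bundle is $(2n-1)!!\,(x^2)^n$, with $x^2\in\{2,46,276\}$.
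This is prime to $\ell$, so the line bundle has nonzero class in $H^1(M,\Omega^1)$.
Therefore
\[
H^0(M,\Omega^2)^G=H^2(M,\cO)^G=0 .
\]
We also have $H^2(M,T_M)=H^2(M,\Omega^1)=0$.
Since $23$ is invertible in $k$, the variety $M$ lifts formally with its action.
A linearized ample line bundle lifts as well, because its obstructions lie in $H^2(M,\cO)^G$.
So the formal lift is algebraizable.
\qed

\section{Two formulas for linearized objects}\label{sec:formulas}

\subsection{Statement of the formulas}

The $G$-module $H^2(M(h))=h^\perp\otimes\overline\Q_{23}$ is the regular representation, and $H^4(M(h))$ is its symmetric square.
So $\Phi$ has trace zero on $H^2$, $H^4$ and $H^6$, and the Lefschetz formula gives
\begin{equation}\label{eq:two}
\ctop(M(h)^G)=2 .
\end{equation}
Choose a fixed point $W\in M(h)$.

Let $\cC$ be the dg category of perfect complexes on $Y$.
The automorphism groups of $\mathrm{id}_\cC$ and of $W$ are both $k^\times$, and neither has negative self-extensions.
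Hence the automorphism space of the pair $(\cC,W)$ is discrete, and equals the stabilizer of the isomorphism class of $W$ in the group of autoequivalences.
It follows that $G$ acts coherently on $\cC$ and that $W$ is linearized.

We write $\Hom_G$, $\Ext_G$ and $\chi_G$ for morphisms, extensions and the Euler form of linearized objects.
Serre duality takes the form
\[
\Ext^i_G(E,F)^\vee\cong\Ext^{2-i}_G(F,SE),
\]
where $S$ is the twist by a character of $G$.
The symplectic form of $M(h)$ at $W$ is the Serre pairing on $\Ext^1(W,W)$.
So this character is nontrivial by Proposition \ref{prop:lift}.

Let $R=\Z[\eta]/(\eta^{23}-1)$, with the involution $\bar\eta=\eta^{-1}$. Put
\[
[r]=\eta^r+\eta^{-r},\qquad \nu=1+\eta+\dots+\eta^{22}.
\]
An element of $R$ is determined by its class modulo $\nu$ and its value at $\eta=1$.
For linearized objects define
\[
K(E,F)=\sum_{j\in\Z/23}\chi_G(S^jE,F)\,\eta^{2j+1}\in R .
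\]
This is additive in triangles, and
\[
K(F,E)=\overline{K(E,F)},\quad K(E,SF)=\eta^2K(E,F),\quad K(E,F)|_{\eta=1}=-v(E)\cdot v(F).
\]
The coefficient of $\eta$ is $\chi_G(E,F)$.
If $E$ is stable, then
\begin{equation}\label{eq:tangent}
K(E,E)=[1]-\sum_j\dim\Ext^1_G(S^jE,E)\,\eta^{2j+1}.
\end{equation}
The sum records the action of $G$ on the tangent space of the moduli space.
For a suitable identification of the character group with $\F_{23}$, a term $\eta^w$ stands for the weight $w-1$.

For linearized families $\cE,\cF$ over smooth projective varieties $T,T'$, we define $K(\cE,\cF)\in H^{\mathrm{ev}}(T\times T')\otimes R$ by the same formula.
Here $\chi_G$ is replaced by the Chern character of the relative $\RHom_G$.

\begin{prop}\label{prop:rankone}
We have $K(W,W)\,K(\cE,\cF)\equiv K(\cE,W)\boxtimes K(W,\cF)\pmod\nu$.
\end{prop}

Note that $K(W,W)$ is nonzero modulo $\nu$, since its value at $1$ is $-2$.
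At $\eta=1$, the class $K(\cE,\cF)$ is computed by Riemann--Roch on $Y$, which has no odd cohomology.
The proposition therefore implies
\begin{equation}\label{eq:even}
\ch\RHom_G(\cE,\cF)\in H^{\mathrm{ev}}(T)\otimes H^{\mathrm{ev}}(T').
\end{equation}

For $v\in\{h,y,y',u\}$, let $\widetilde M(v)$ be the scheme of linearized stable objects with vector $v$.
It is a torsor over the smooth projective scheme $M(v)^G$ under $\langle S\rangle\cong\Z/23$ (compare \cite{BO}).
The pullback $\cE$ of the universal family is linearized, and $S^*\cE\cong S\cE$.
The tangent space at $E$ is $\Ext^1_G(E,E)$.

\begin{prop}\label{prop:diag}
Let $T$ be a union of components of $\widetilde M(v)$ of dimension $d\geq1$, on which $K(W,E)$ is constant.
Let $\Delta$ be the diagonal of $T\times T$, and let $\Gamma$ be the part of the graph of $S$ lying in $T\times T$. Then
\[
c_d\bigl(-\RHom_G(\cE_1,\cE_2)\bigr)=[\Delta]+(-1)^d[\Gamma].
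\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:rankone}}

Let $\bK$ denote $K(1)$-local algebraic $K$-theory at the prime $23$.
By Thomason's theorem \cite{Th}, on smooth varieties over $k$ it is $23$-adic \'etale $K$-theory.
Thus $\bK(k)$ is the $23$-completion of $KU$, and $\bK(T)$ is a perfect $\bK(k)$-module.
The module $\bK(\cC)$ is free, with $\pi_0=\Lambda\otimes\Z_{23}$ and $\pi_1=0$, and
\[
\bK(Y\times T')=\bK(\cC)\otimes_{\bK(k)}\bK(T').
\]
For the trivial action we have $\pi_0\bigl(\bK(T)^{hG}\bigr)=\pi_0\bK(T)\otimes R(G)$, where $R(G)$ is the representation ring.

The element $x_0$ satisfies $\sum_ig^ix_0=u$ and $(1-g)x_0=(0,5(1-\zeta))$.
Hence $h,x_0,gx_0,\dots,g^{22}x_0$ is a basis of $\Lambda\otimes\Z_{23}$.
An object with vector $x_0$ and the linearized object $W$ therefore give an equivariant equivalence
\[
\mathrm{Ind}_1^G\,\bK(k)\ \oplus\ \bK(k)\ \xrightarrow{\ \sim\ }\ \bK(\cC).
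\]
Tensor with $\bK(T')$ and take homotopy fixed points.
We see that the class of $\cF$ is the sum of an induced class and a class $W\boxtimes a$, with $a\in\pi_0\bK(T')\otimes R(G)$.

Now apply the equivariant functor $\RHom(\cE,-)$.
It sends induced classes to multiples of the regular representation. So
\[
K(\cE,\cF)\equiv K(\cE,W)\boxtimes\ch(a)\pmod\nu ,
\]
where the character defining $S$ is identified with $\eta^2$.
Taking $\cE=W$ gives $K(W,\cF)\equiv K(W,W)\ch(a)$.
The two congruences together prove the proposition.
\qed

\subsection{Proof of Proposition \ref{prop:diag}}

We adapt the method of Ellingsrud--Str{\o}mme \cite{ES} and Markman \cite{Ma1}.
In our setting the two degeneracy loci are disjoint.

Represent $\RHom_G(\cE_1,\cE_2)$ by vector bundles $V_0\to V_1\to V_2$.
By Proposition \ref{prop:rankone} this complex has rank $1-d$ everywhere.
The first map fails to be injective exactly on $\Delta$, where its kernel is a trivial line bundle.
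Its normal derivative there is the Kodaira--Spencer isomorphism, so the degeneracy scheme is $\Delta$.
By Serre duality, the second map behaves dually along $\Gamma$.
Since $S$ acts freely, $\Delta\cap\Gamma=\emptyset$.

Blow up $\Delta$ and $\Gamma$, with exceptional divisors $D$ and $D'$.
Let $V$ be the quotient of $\ker(V_1\to V_2)$ by the saturation of $V_0$.
This is a vector bundle of rank $d-1$, and
\[
[V_1]-[V_0]-[V_2]=[V]+[\cO_D(D)]-[\cO_{D'}].
\]
The total Chern class of the right side is $c(V)(1+D-D')$.
Its part of degree $d$ is $c_{d-1}(V)(D-D')$.

On a fiber $\PP^{d-1}$ of $D$ we have $V=\cO^d/\cO(-1)$, so $c_{d-1}(V)$ has degree $1$.
On a fiber of $D'$ the bundle $V$ is the dual of this, and the degree is $(-1)^{d-1}$.
Pushing forward gives the formula.
\qed

\section{Fixed points in dimensions 4 and 14}\label{sec:points}

We use the localization formula modulo $23$ (see \cite{tD}).
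Let $G$ act on a compact complex manifold $M$ of dimension $n$, and let $\alpha\in H_G^{2j}(M,\F_{23})$. Then
\[
\sum_{T\subset M^G}\int_T\frac{\alpha}{c_{\mathrm{top}}(N_{T/M})}
\]
is $0$ if $j<n$ and is $\int_M\alpha$ if $j=n$.
By Proposition \ref{prop:lift}, this applies to the equivariant Chern classes of the tangent bundles of our moduli spaces.

\subsection{Dimension 4}

\begin{prop}\label{prop:four}
The scheme $M(h)^G$ consists of two points.
They can be named $W,W'$ and linearized so that $K(W,W')=-[4]$ and
\[
\beta:=K(W,W)=[1]-[2]-[6],\qquad \beta':=K(W',W')=[1]-[3]-[10].
\]
\end{prop}

\begin{proof}
For $E\in\widetilde M(h)$, the locally constant element $K(W,E)$ has value $-2$ at $1$.
So it is not fixed by multiplication by $\eta^2$.
Hence every component $T$ of $\widetilde M(h)$ maps isomorphically to a component of $M(h)^G$, and $\Gamma$ does not meet $T\times T$.
By Proposition \ref{prop:diag} and \eqref{eq:even}, $T$ has no odd cohomology.
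By \eqref{eq:two}, $M(h)^G$ is either $\PP^1$ or two points.

We apply localization to $1$ and to the sum of the squares of the Chern roots of the tangent bundle.
All equations in the rest of this proof are in $\F_{23}$.

Suppose the fixed locus is $\PP^1$.
By Serre duality, its normal bundle has weights $-2,\ i-1,\ -i-1$ and degrees $-2,\ a,\ -a$, for some $a$ and some $i\ne\pm1$.
The two localization equations are
\[
1+\frac{2ai}{i^2-1}=0,\qquad 4+2ai=0 .
\]
They give $i^2=5$, which is not a square modulo $23$.

So there are two points $W,W'$.
Write $\beta=[1]-[i]-[j]$ and $\beta'=[1]-[i']-[j']$, where none of $i,j,i',j'$ is $\pm1$.
Now the two localization equations give $i^2+j^2=i'^2+j'^2$; call this number $s$.
The complex $\RHom(W,W')$ is a two-dimensional space in degree $1$.
We can therefore choose the linearization of $W'$ so that $K(W,W')=-[m]$ for some $m$.
Proposition \ref{prop:rankone} gives $\beta\beta'=[m]^2$.

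Substitute $\eta=e^t$ in $\F_{23}[t]/(t^{11})$. Put
\[
A=\cosh it+\cosh jt-\cosh t-\cosh mt,
\]
and define $A'$ likewise from $i',j'$. The relation becomes
\[
(A+A')\cosh mt+AA'=0 .
\]
The coefficient of $t^2$ gives $s=1+m^2$.
Put $\delta=i^2j^2-m^2$.
It is nonzero, since otherwise $\{i^2,j^2\}=\{1,m^2\}$.
The coefficient of $t^4$ gives $i'^2j'^2-m^2=-\delta$.
By Newton's identities,
\[
A\equiv-A'\equiv-\delta\Bigl(\frac{t^4}{12}+\frac{s\,t^6}{240}\Bigr)\pmod{t^8},
\qquad
A+A'=\delta^2\Bigl(\frac{4t^8}{8!}+\frac{10s\,t^{10}}{10!}\Bigr).
\]
So the coefficient of $t^{10}$ gives
\[
\frac{10s}{10!}+\frac{2m^2}{8!}-\frac{s}{1440}=0 .
\]
Since $8!=1$, $10!=-2$ and $1/1440=5$, this says $m^2=5s$.
Hence $m^2=16$ and $s=17$.

The ways of writing $17$ as a sum of two squares are $1+16$, $2^2+6^2$ and $3^2+10^2$.
The first is excluded.
As $\delta\ne-\delta$, the two points have different pairs, so both of the others occur.
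\end{proof}

Proposition \ref{prop:rankone} holds with either fixed point in the role of $W$.
We keep the names just chosen.
Call $(b,b')=(K(W,F),K(W',F))$ the \emph{type} of a linearized object $F$.
The types of $W$ and $W'$ are
\[
\tau_W=(\beta,-[4]),\qquad \tau_{W'}=(-[4],\beta').
\]
Proposition \ref{prop:rankone} gives $\beta b'=-[4]b$, so $b$ determines the type.

\begin{lem}\label{lem:move}
Let $V\in\{W,W'\}$.

\textup{(1)} Let $F\in\widetilde M(y)$ have type $\tau$.
If the coefficient of $\eta^r$ in $K(V,F)$ is negative, then $\widetilde M(y')$ has a point of type $\tau+\eta^{r+1}\tau_V$, which is an extension of $F$ by a twist of $V$.

\textup{(2)} Let $F\in\widetilde M(y')$ have type $\tau$.
If the coefficient of $\eta^r$ in $K(V,F)$ is positive, then $\widetilde M(y)$ has a point of type $\tau-\eta^{r-1}\tau_V$.
\end{lem}

\begin{proof}
Write $r=2j+1$.
By stability and Serre duality, $\Ext^i(V,F)=0$ for $i\ne0,1$.
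In case (1) we get $\Ext^1_G(F,S^{j+1}V)\cong\Ext^1_G(S^jV,F)^\vee\ne0$, and we take a nonsplit extension.
In case (2) we take the cone of a nonzero morphism $S^jV\to F$, which is a nonsplit extension of $S^jV[1]$ by $F$.
Both objects are stable by Lemma \ref{lem:ext}.
\end{proof}

\subsection{Dimension 14}

\begin{prop}\label{prop:fourteen}
There are $F\in\widetilde M(y)$ and $F'\in\widetilde M(y')$ with
\[
K(W,F)=[7]-1,\qquad K(W,F')=1-[7].
\]
\end{prop}

The proof is a finite computation in $R$.
Let $e\in R$ be the symmetric element in the first row of the following table.
The table gives the coefficients of $\eta^{\pm r}$.
\[
\begin{array}{c|rrrrrrrrrrrr}
r&0&1&2&3&4&5&6&7&8&9&10&11\\ \hline
e&-1&2&2&-2&0&3&0&-1&2&0&-2&2\\
{[1]e}&4&1&0&2&1&0&2&2&-1&0&2&0\\
{[2]e}&4&0&-1&5&2&-3&2&3&-2&1&4&-2\\
{[6]e}&0&2&2&-2&0&4&1&0&2&0&-1&3
\end{array}
\]
We see that $\beta e=1-\nu$ and that $e$ has value $11$ at $1$.
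Multiplying out also gives
\begin{align}
e([6]-1)^2-\nu&=[1]-[2]-[3]-[5]-[7]-[8]-[9]-[10],\label{eq:six}\\
e([7]-1)^2-\nu&=[1]-[3]-[6]-[7]-[8]-[9]-[10]-[11].\label{eq:seven}
\end{align}

For $F\in\widetilde M(y)$ put $b=K(W,F)$ and $\rho=K(F,F)$.
Their values at $1$ are $1$ and $-12$.
By \eqref{eq:tangent} we can write
\[
\rho=[1]-\sum_{r=0}^{11}m_r[r],\qquad m_r\in\Z_{\ge0},\quad \sum m_r=7 .
\]
Here $m_1$ is the dimension of the fixed component through $F$.
Proposition \ref{prop:rankone} gives
\begin{equation}\label{eq:rho}
\beta\rho=b\bar b+\nu,\qquad \rho=e\,b\bar b-\nu .
\end{equation}
Let $\|b\|^2$ be the sum of the squares of the coefficients of $b$.
The constant term of the first equation is
\begin{equation}\label{eq:norm}
\|b\|^2=1-2m_1+2m_2+2m_6 .
\end{equation}

\begin{lem}\label{lem:isolated}
For every $F\in\widetilde M(y)$ we have $m_1=0$ and $m_0+m_4+m_6+m_{11}\le2$.
For some $F$ we have $m_2=0$.
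\end{lem}

\begin{proof}
Let $c$ be $[6]-1$ or $[7]-1$, and put $\kappa=ecb-\nu$.
Then $\kappa\bar\kappa=(ec^2-\nu)\rho$, since the two sides agree modulo $\nu$ and at $\eta=1$.
The coefficients of $\kappa$ are integers with sum $-12$.
So the constant term of $\kappa\bar\kappa$ is at least $12$.
By \eqref{eq:six} and \eqref{eq:seven} this means
\[
m_0+2m_1+m_4+m_6+m_{11}\le2,\qquad m_0+2m_1+m_2+m_4+m_5\le2 .
\]
If $m_1>0$, then $m_2=m_6=0$, which contradicts \eqref{eq:norm}.

Thus all fixed points are isolated.
Twist the tangent bundle of $M(y)$ by the character that makes the weight corresponding to $\eta^2$ trivial.
If $m_2>0$ at every fixed point, the equivariant top Chern class of this bundle vanishes at all of them.
Localization then gives $23\mid\ctop(M(y))$.
But by G\"ottsche's formula $\ctop(M(y))=5930496\equiv15\pmod{23}$.
\end{proof}

\begin{lem}\label{lem:three}
If $m_2=0$, then $\|b\|^2=3$.
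\end{lem}

\begin{proof}
By \eqref{eq:norm} and Lemma \ref{lem:isolated}, we must exclude $m_6=0$ and $m_6=2$.
If $m_6=0$, then $b$ is a power of $\eta$.
So $\rho=e-\nu$, which gives $m_2=-1$.

Suppose $m_6=2$. Then $m_0=m_4=m_{11}=0$ and
\[
m_3+m_5+m_7+m_8+m_9+m_{10}=5 .
\]
Let $a_r$ be the coefficient of $\eta^r$ in $b\bar b=\beta\rho-\nu$. We have
\begin{align*}
a_2&=m_8-m_3,& a_7&=m_5-m_8+m_9+m_{10}-4,\\
a_5&=m_3+m_7-4,& a_9&=m_3+m_7-m_{10}-1,\\
a_6&=m_8-m_5-m_7-1,& a_{10}&=m_7+m_8-m_9-1 .
\end{align*}
Since $\|b\|^2=5$, the positive coefficients of $b$ sum to at most $3$ and the negative ones to at least $-2$.
Hence $\sum_{r\in I}a_r\ge-6$ for every $I\subset\{1,\dots,11\}$.
The sets $\{5,6,7\}$, $\{2,5,6,7,10\}$ and $\{2,5,6,7,9,10\}$ give
\[
m_3+m_9+m_{10}\ge3,\quad m_7+2m_8+m_{10}\ge4,\quad m_3+2m_7+2m_8\ge5 .
\]
The first inequality says $m_5+m_7+m_8\le2$.
If $m_7+m_8\le1$, the other two force $m_3+m_7+m_8+m_{10}\ge6$, which is impossible. Therefore
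\[
m_5=0,\quad m_7=2-m_8,\quad m_3\ge1,\quad m_{10}\ge2-m_8,\quad m_9\le m_8 .
\]
Evaluate at $\eta=\exp(20\pi i/23)$.
With coefficients rounded to three decimals, $\beta/2=-0.824$ and
\begin{align*}
\rho/2&=0.634+0.335m_3-0.963m_7+0.991m_8-0.854m_9+0.577m_{10}\\
&\ge0.197+0.523m_8 .
\end{align*}
The total rounding error is less than $0.01$.
So $\beta\rho<0$, whereas $\beta\rho=|b|^2$ by \eqref{eq:rho}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fourteen}]
Take $F$ with $m_2=0$.
By Lemma \ref{lem:three}, after changing the linearization we have $b=\eta^i+\eta^j-1$ with $0,i,j$ distinct.
Then $b\bar b=3-[i]-[j]+[i-j]$.
Let $f_r(n)$ be the coefficient of $\eta^n$ in $[r]e$.
By \eqref{eq:rho}, the conditions $m_1=0$ and $m_2=0$ read
\[
f_1(i)+f_1(j)-f_1(i-j)=4,\qquad f_2(i)+f_2(j)-f_2(i-j)=5 .
\]
From the table, the solutions $\{i,j\}$ of the first equation are
\[
\pm\{3,-6\},\quad\{6,-6\},\quad\{7,-7\},\quad\pm\{7,-1\}.
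\]
The second equation leaves $\{7,-7\}$ and $\pm\{7,-1\}$.

Suppose $b=\eta^{-7}+\eta-1$.
By \eqref{eq:rho}, the coefficient of $\eta^8$ in $\rho$ is $6-4+1-2-1=0$.
Lemma \ref{lem:move}(1), with $V=W$ and $r=0$, gives a stable object $F_1$ with
\[
K(F_1,F_1)=\rho+\eta^{-1}b+\eta\bar b+\beta .
\]
The coefficient of $\eta^8$ here is $1$, contrary to \eqref{eq:tangent}.

Now consider the following four types.
\[
\begin{array}{l|l|l}
&b&b'\\ \hline
\tau_0&[7]-1&1+[3]-[11]\\
\tau_1=\tau_0+\eta^{12}\tau_{W'}&\eta^7-1-\eta^8&1+[3]+\eta^{13}-\eta^2-\eta^9-\eta^{12}-\eta^{15}-\eta^{22}\\
\tau_2=\tau_1-\eta^6\tau_W&\eta^4+\eta^{12}-\eta^5&1+[3]+[10]-\eta^9-\eta^{12}-\eta^{15}-\eta^{22}\\
\tau_3=\tau_2+\tau_{W'}&\eta^{12}-\eta^5-\eta^{19}&1+\eta-\eta^9-\eta^{12}-\eta^{15}
\end{array}
\]
The first row satisfies $\beta b'=-[4]b$, both sides being $[4]-[3]-[11]$.
Hence all four rows do.
The two remaining cases $\{7,-7\}$ and $\{7,-1\}$ thus show that $\tau_0$ or $\tau_2$ occurs on $\widetilde M(y)$.

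Lemma \ref{lem:move} allows the following steps, each labeled by its pair $(V,r)$:
\[
\tau_2\xrightarrow{(W,5)}\tau_1\xrightarrow{(W',13)}\tau_0
\xrightarrow{(W',11)}\tau_1\xrightarrow{(W,7)}\tau_2\xrightarrow{(W',22)}\tau_3 .
\]
So in either case $\tau_0$ occurs on $\widetilde M(y)$ and $\tau_3$ occurs on $\widetilde M(y')$.
Since $\tau_3=-\eta^{12}\tau_0$, a change of linearization completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $T\subset\widetilde M(u)$ be the open and closed subscheme on which $K(W,E)=0$.
For $E\in T$, Proposition \ref{prop:rankone} gives $K(E,E)=-2\nu$.
By \eqref{eq:tangent}, $T$ has pure dimension $3$.

We first find a line in $T$.
Take $F,F'$ as in Proposition \ref{prop:fourteen}.
Proposition \ref{prop:rankone} and $y\cdot y'=11$ give
\[
K(F,F')=-K(F,F)-\nu .
\]
The coefficient of $\eta$ in $K(F,F)$ is $1$, so $\chi_G(F,F')=-2$.
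By stability and Serre duality, $\Ext^i(F,F')=0$ for $i\neq1,2$.
Hence $\dim\Ext^1_G(F,F')\ge2$, and we obtain a family of nonsplit extensions
\begin{equation}\label{eq:line}
F'\boxtimes\cO_{\PP^1}(1)\longrightarrow\cE'\longrightarrow F\boxtimes\cO_{\PP^1}.
\end{equation}
Its members are stable by Lemma \ref{lem:ext}, and they satisfy $K(W,-)=0$.
This defines a morphism $\PP^1\to T$.
Let $T_0$ be the component containing its image.

Next we show that $S$ preserves $T_0$, by a variant of the connectedness argument in \cite{KLS}.
For $E\in T$, the class $K(E,\cE|_{T_0})$ is zero modulo $\nu$, and its value at $\eta=1$ depends only on $v(E)=u$.
So the degree of $c_3(-\RHom_G(E,\cE))$ on $T_0$ is independent of $E$.
By Proposition \ref{prop:diag} this degree is $1_{T_0}(E)-1_{T_0}(SE)$, where $1_{T_0}$ is the indicator function.
Its sum over an $S$-orbit is zero, so it is always zero.
Thus $ST_0=T_0$.
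The quotient $X_0=T_0/\langle S\rangle$ is a component of $M(u)^G$, and $T_0\to X_0$ is a connected cyclic \'etale cover of degree $23$.

We claim that $c_1(T_0)=0$ in $H^2(T_0)$.
The Chern character of the tangent bundle is $1$ minus the coefficient of $\eta$ in the restriction of $K(\cE,\cE)$ to the diagonal.
At $\eta=1$ this restriction has no part in $H^2$, because $\RHom(\cE,\cE)$ is self-dual.
Modulo $\nu$ it is a constant multiple of $K(\cE,W)K(W,\cE)$.
Both factors vanish in degree zero, so again there is no part in $H^2$.
This proves the claim.

Now we compute the Euler characteristic.
On $T_0\times T_0$, Proposition \ref{prop:diag} says that
\[
[\Delta]-[\Gamma]=c_3\bigl(-\RHom_G(\cE_1,\cE_2)\bigr).
\]
By \eqref{eq:even}, $S$ acts trivially on the odd cohomology of $T_0$.

For a $23$rd root of unity $\xi\ne1$, let $\gamma_\xi\in H^{\mathrm{ev}}(T_0)$ be the value of $K(W,\cE)$ at $\eta=\xi$.
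It has no part in degree zero, and $S^*\gamma_\xi=\xi^2\gamma_\xi$.
By Proposition \ref{prop:rankone}, the K\"unneth components of $[\Delta]-[\Gamma]$ on the second factor lie in the ring generated by the $S$-invariant classes and the homogeneous parts of the $\gamma_\xi$.
So every eigenspace of $S^*$ with eigenvalue different from $1$ lies in this ring.
In particular, the $\xi^2$-eigenspace in $H^2(T_0)$ is spanned by the degree two part of $\gamma_\xi$.

By \eqref{eq:line}, this part has degree $1-\xi^7-\xi^{-7}\ne0$ on $\PP^1$.
So each nontrivial character of $\langle S\rangle$ occurs exactly once in $H^2(T_0)$.
By duality it occurs once in $H^4(T_0)$, and it occurs in no other degree.
Since the action is free, the virtual representation $\sum(-1)^iH^i(T_0)$ is $\ctop(X_0)$ times the regular representation.
Therefore $\ctop(X_0)=2$.

Finally, lift $M(u)$ with its action by Proposition \ref{prop:lift}.
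The fixed scheme is smooth and projective over the Witt ring.
One of its components lifts $X_0$, and the \'etale cover $T_0\to X_0$ lifts with it.
Embed the Witt ring in $\C$, and let $X$ be the complex fiber of this component.
By smooth and proper base change, $X$ is a smooth projective threefold with $c_1(X)=0$ in rational cohomology and $\ctop(X)=2$.
It has a connected cyclic \'etale cover of degree $23$.

By the Beauville--Bogomolov theorem \cite{Be1}, some finite \'etale cover of $X$ is an abelian threefold, the product of a K3 surface and an elliptic curve, or a simply connected Calabi--Yau threefold.
The first two have Euler characteristic zero, so the third case holds.
Hence $\pi_1(X)$ is finite and $h^{1,0}(X)=h^{2,0}(X)=0$.
Since $\chi(\cO_X)=c_1c_2/24=0$, we get $h^{3,0}(X)=1$, so the canonical bundle is trivial.
This proves Theorem \ref{thm:main}.
\qed

\end{document}
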